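\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\ls}{\lesssim}

\title{Hyperbolic corners in sparse subsets of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M_d(R)$ be the supremum of the measures of subsets of $[0,R]^d$ containing no configuration $x,x+t_1e_1,\ldots,x+t_de_d$ with $t_i>0$ and $t_1\cdots t_d=1$. We prove that $M_2(R)=R^2\exp(-\Theta(\sqrt{\log R}))$. The best earlier bounds were $R\log R$ from below and $R^2(\log R)^{-1/4+o(1)}$ from above. We also prove that $M_d(R)=O(R^{d-c_d})$, with $c_d>0$, in every dimension $d\geq3$.
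\end{abstract}

\maketitle

\section{Introduction.}

Much of geometric Ramsey theory asks how sparse a set can be and still be forced to contain a prescribed pattern. Often the pattern is prescribed up to similarity. Here we prescribe its volume and the directions of its edges: we look for right simplices of a given volume whose legs are parallel to the coordinate axes. Graham \cite{Gr} showed in 1980 that every finite coloring of $\R^d$ produces a monochromatic simplex of this kind.

\medskip

For measurable subsets of a cube of side $R$, the known density theorems save a power of $\log R$. Kova\v{c} \cite{Ko} obtained such a saving with one extra ambient dimension, in which one leg may rotate. Bulj and Kova\v{c} \cite{BK} removed the extra dimension for triangles. They call the triple $(x,y)$, $(x+t,y)$, $(x,y+1/t)$, $t>0$, a \emph{hyperbolic corner}. Building on Christ-Durcik-Roos \cite{CDR}, they proved that a subset of $[0,R]^2$ without hyperbolic corners has measure $O(R^2(\log\log R/\log R)^{1/4})$.

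\medskip

The known examples are far smaller. The largest, also from \cite{BK}, is a union of thin strips of total measure comparable to $R\log R$. Thus even the correct power of $R$ was undetermined.

\medskip

We show that the extremal density in the plane is $\exp(-\Theta(\sqrt{\log R}))$, and that in higher dimensions a power of $R$ can be saved. The upper bounds adapt the scheme by which Iosevich and Magyar \cite{IM} found simplices in sets of large Hausdorff dimension. One first moves to a scale at which the set looks almost full dimensional, with universal constants. The count of configurations is then positive at a coarse resolution, and a power gain at high frequencies shows that the finer resolutions cannot cancel it. We apply this scheme to the sections of a set by lines parallel to the axes. The lower bound in the plane comes from a new construction. It has the same size as Behrend's example \cite{Be}, but it is built from Diophantine approximation in planar lattices.

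\section{Main results.}

Let $d\geq2$ and let $e_1,\ldots,e_d$ be the standard basis of $\R^d$. A \emph{hyperbolic corner} in $\R^d$ is a set
\[
\{x,\ x+t_1e_1,\ \ldots,\ x+t_de_d\},\qquad t_1,\ldots,t_d>0,\quad t_1\cdots t_d=1.
\]
Let $M_d(R)$ be the supremum of $|A|$ over all measurable sets $A\subseteq[0,R]^d$ which contain no hyperbolic corner.

\begin{thm}\label{T1}
There are absolute constants $c,C>0$ such that for all sufficiently large $R$,
\[
R^2\exp\big(-C\sqrt{\log R}\big)\ \leq\ M_2(R)\ \leq\ R^2\exp\big(-c\sqrt{\log R}\big).
\]
\end{thm}

\begin{remark}
Both inequalities improve \cite[Theorem 1]{BK}. In particular $M_2(R)=R^{2-o(1)}$, so no power saving is possible in the plane. We do not determine the constant in the exponent.
\end{remark}

\begin{thm}\label{T2}
For every $d\geq3$ there is $c_d>0$ such that $M_d(R)\leq R^{d-c_d}$ for all sufficiently large $R$.
\end{thm}

\begin{remark}
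The slab $|x_1+\cdots+x_d-dR/2|<1/2$ contains no hyperbolic corner, so $M_d(R)\gtrsim R^{d-1}$. Our $c_d$ is small, and we do not know the true exponent for $d\geq 3$.
\end{remark}

The construction in the plane gives a whole coloring, and it excludes all four orientations of the triangle at once.

\begin{thm}\label{T3}
There is an absolute constant $C$ such that for every $R\geq3$ the plane can be partitioned into at most $\exp(C\sqrt{\log R})$ Borel sets, none of which contains three points
\[
(x,y),\quad (x+s,y),\quad (x,y+t)\qquad\text{with}\quad |st|=1,\quad |s|,|t|\leq R.
\]
\end{thm}

The lower bound in Theorem \ref{T1} follows by taking the color class which is largest in $[0,R]^2$.

\begin{remark}
These results give the order of growth in the measurable form of Graham's theorem. The side length needed for every measurable $r$-coloring of a cube to have a monochromatic hyperbolic corner is $\exp(\Theta(\log^2r))$ if $d=2$, and $r^{\Theta(1)}$ if $d\geq3$. For the lower bound when $d\geq3$, color by parallel slabs.
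\end{remark}

Implicit constants depend only on $d$ and on fixed cut-off functions. Apart from textbook facts, the only result we quote is Lemma \ref{Lsmooth}.

\section{The upper bound in Theorem \ref{T1}.}

The notation introduced first is used again in Section 4, so for the moment $d\geq2$ is arbitrary. As $M_d$ is monotone, we may take $R=2^n$ with $n$ a large integer. Let $A\subseteq[0,R)^d$ be a Borel set of density $\de=|A|/R^d>0$ with no hyperbolic corner, and let $\mu$ be the normalized Lebesgue measure on $A$.

For $1\leq i\leq d$ and an integer $j\leq n$, partition the cube into segments parallel to $e_i$, along which the $i$-th coordinate runs over a dyadic interval of length $2^j$. We call them $(i,j)$-\emph{segments}. Let $F^i_j(x)$ be the proportion of the $(i,j)$-segment through $x$ which is occupied by $A$. It is positive $\mu$-almost everywhere. If $g$ is constant on $(i,j)$-segments, then
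\begin{equation}\label{cond}
\int g\,d\mu=|A|^{-1}\int g\,F^i_j\,dx.
\end{equation}
We measure the concentration of $A$ scale by scale with entropy, in the spirit of \cite{HS}. Put
\[
H^i_j:=\int\log F^i_j\,d\mu=|A|^{-1}\int F^i_j\log F^i_j\,dx.
\]
By the convexity of $u\log u$ and the bound $F^i_j\leq1$,
\begin{equation}\label{budget}
\log\de\leq H^i_n\leq H^i_{n-1}\leq\cdots\leq0.
\end{equation}
The difference $H^i_{j-k}-H^i_j$ is the relative entropy of the probability density $F^i_{j-k}/|A|$ with respect to $F^i_j/|A|$. Hence by Pinsker's inequality,
\begin{equation}\label{pinsker}
\|F^i_{j-k}-F^i_j\|_1\leq|A|\,\big(2(H^i_{j-k}-H^i_j)\big)^{1/2}.
\end{equation}

Fix a smooth function $0\leq\zeta\leq1$, supported in $[1/2,2]$ and equal to $1$ on $[1,3/2]$. Fix also an even smooth function $\phi\geq0$ of integral $1$, supported in $[-20,20]$ and positive on $[-10,10]$, and write $\phi_t(x)=t^{-1}\phi(x/t)$.

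Now let $d=2$, and let $*_1$, $*_2$ denote convolution in the first and second variable. For $\la>0$ and $0<\eps\leq1$ define
\[
\mathcal N^\eps_\la(A):=\int \1_A(x,y)\,(\1_A*_1\phi_{\la\eps})(x+\la u,y)\,(\1_A*_2\phi_{\eps/\la})\Big(x,y+\frac1{\la u}\Big)\,\zeta(u)\,du\,dx\,dy,
\]
and let $\mathcal N^0_\la(A)$ be the same expression without the convolutions. The high frequency estimate we need is the following consequence of the hyperbolic version of the smoothing inequality of \cite{CDR}.

\begin{lemma}[Bulj-Kova\v{c} {\cite[Section 2.3, Lemma 6]{BK}}]\label{Lsmooth}
There is $\sigma>0$ such that for every bounded measurable $A\subseteq\R^2$, every $\la>0$ and every $0<\eps\leq1$,
\[
|\mathcal N^0_\la(A)-\mathcal N^\eps_\la(A)|\ls\eps^\sigma|A|.
\]
\end{lemma}

We combine it with a lower bound at a well chosen scale.

\begin{lemma}\label{Lmain}
Let $k\geq3$ be an integer with $k\log(1/\de)\leq10^{-9}n$, and let $\eps=2^{3-k}$. Then $\mathcal N^\eps_\la(A)\gtrsim\de^2|A|$ for some $\la>0$.
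\end{lemma}

\begin{proof}
By \eqref{budget}, the sum of
\[
(H^1_{3+j-k}-H^1_{3+j})+(H^2_{3-j-k}-H^2_{3-j})
\]
over $|j|\leq n-3$ is at most $2k\log(1/\de)$. So for some such $j$ this quantity is at most $2\cdot10^{-9}$. Put $\la=2^j$ and
\[
G_1=F^1_{3+j},\quad g_1=F^1_{3+j-k},\quad G_2=F^2_{3-j},\quad g_2=F^2_{3-j-k}.
\]
By \eqref{pinsker}, $\|g_i-G_i\|_1\leq10^{-4}|A|$ for $i=1,2$. We call the segments which define $G_1$ and $G_2$ \emph{long}; their lengths are $8\la$ and $8/\la$. Let $\beta_i$ be the proportion of the long segment on which $g_i<G_i/2$. For $i=1,2$ we discard three sets of points of $A$, whose measures we estimate using \eqref{cond}.
\begin{itemize}
\item The points with $G_i<\de/10$. Their $\mu$-measure is at most $1/10$.
\item The points in the last quarter of their long segment. The integral of $G_i$ over the union of these quarters is $|A|/4$. Comparing with the integral of $g_i$, their $\mu$-measure is at most $1/4+10^{-4}$.
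\item The points with $\beta_i>1/100$. Their $\mu$-measure is at most $1/50$, because
\[
\int\beta_i\,d\mu=|A|^{-1}\int_{\{g_i<G_i/2\}}G_i\leq2\cdot10^{-4}.
\]
\end{itemize}
The remaining points have $\mu$-measure at least $1/4$. Let $(x,y)$ be one of them. For $1\leq u\leq3/2$ the points $(x+\la u,y)$ and $(x,y+1/(\la u))$ lie in the two long segments through $(x,y)$. Therefore
\[
g_1(x+\la u,y)\geq\de/20\qquad\text{and}\qquad g_2(x,y+1/(\la u))\geq\de/20
\]
for all $u\in[1,3/2]$ outside a set of measure $\frac8{100}+\frac94\cdot\frac8{100}<\frac3{10}$. Finally, $g_1$ and $g_2$ are averages over segments of lengths $\la\eps$ and $\eps/\la$. Thus $\1_A*_1\phi_{\la\eps}\gtrsim g_1$ and $\1_A*_2\phi_{\eps/\la}\gtrsim g_2$, and the lemma follows.
\end{proof}

Since $A$ has no hyperbolic corner, $\mathcal N^0_\la(A)=0$ for all $\la$. Take $k=\lceil C\log(2/\de)\rceil$ with $C$ a large constant. Then the conclusion of Lemma \ref{Lmain} contradicts Lemma \ref{Lsmooth}, so its hypothesis must fail. This gives $\log^2(2/\de)\gtrsim n$, which is the upper bound in Theorem \ref{T1}.

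\section{Proof of Theorem \ref{T2}.}

In the plane the gain $\eps^\sigma$ had to beat a power of $\de$. For $d\geq3$ there is a gain on each line separately, and it only has to beat the loss allowed by a Frostman condition, as in \cite{IM}. We first show that such a condition holds, with constant $1$, at most points and most scales. This takes the place of \cite[Lemma 1]{IM}. For $0<\ga\leq1$ let
\[
A^i_j:=\{x\in A:\ 0<F^i_{j-k}(x)\leq2^{\ga k}F^i_j(x)\ \text{ for all } k\geq0\}.
\]

\begin{lemma}\label{Lscale}
For each $i$ we have $\ \sum_{j\leq n}\mu(A\setminus A^i_j)\leq36\,\ga^{-3}\log(1/\de)$.
\end{lemma}

\begin{proof}
We drop the index $i$ and ignore the null set where some $F_l$ vanishes. Let $r_l=\log_2(F_{l-1}/F_l)\leq1$. Let $p_l(x)$ be the share of the left half in the part of $A$ lying on the segment of length $2^l$ through $x$. Then
\[
H_{l-1}-H_l=\int\big(\log2+p_l\log p_l+(1-p_l)\log(1-p_l)\big)\,d\mu\geq2\int(p_l-\tfrac12)^2\,d\mu.
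\]
Call $l$ \emph{heavy} for $x$ if $r_l(x)>\ga/2$. In that case $|p_l(x)-\frac12|>\ga/6$. By \eqref{budget}, the $\mu$-average of the number of heavy indices is at most $18\ga^{-2}\log(1/\de)$.

If $x\notin A_j$, then $r_j+\cdots+r_{j-k+1}>\ga k$ for some $k\geq1$. As $r_l\leq1$, more than $\ga k/2$ indices in the block $\{j-k+1,\ldots,j\}$ are heavy. Take such a block for the largest $j$ with $x\notin A_j$, then one for the largest such $j$ below that block, and so on. The blocks are disjoint and cover all $j$ with $x\notin A_j$. So the number of these $j$ is at most $2/\ga$ times the number of heavy indices.
\end{proof}

Let $W=2^p$ be the least power of two with $W\geq32d$. For a finite measure $\nu$ on $[0,W]$ put
\[
K_\tau(t):=\zeta(t)\,t^{-i\tau},\qquad \M\nu(x,\tau):=\int K_\tau(z-x)\,d\nu(z).
\]
The high frequency estimate is the following. Its proof uses the $TT^*$ argument of Stein-Wainger \cite{SW}.

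\begin{lemma}\label{Lmellin}
Suppose that $\nu(J)\leq4W|J|^{23/24}$ for all intervals $J$. Then for $T\geq1$,
\[
\int\int_{|\tau|\geq T}|\M\nu(x,\tau)|^3\,d\tau\,d\nu(x)\ls T^{-1/8}.
\]
\end{lemma}

\begin{proof}
By symmetry and dyadic summation it is enough to treat $T\leq\tau\leq2T$. Let $f=\nu*\phi_{T^{-2}}$. The hypothesis gives $\|f\|_\infty\ls T^{1/12}$, hence $\|f\|_2^2\ls T^{1/12}$. Since $\|K_\tau'\|_\infty\ls T$, we have $|\M\nu-\M f|\ls T^{-1}$ in our range of $\tau$. The substitution $z-x=e^v$ and Plancherel's theorem then give, for every $x$,
\begin{equation}\label{L2}
\int_T^{2T}|\M\nu(x,\tau)|^2\,d\tau\ls\|f\|_2^2+T^{-1}\ls T^{1/12}.
\end{equation}

Next let $\tau(x)\in[T,2T]$ be any measurable function. Define $U:L^2(\R)\to L^2(\nu)$ by $Ug(x)=\int K_{\tau(x)}(z-x)g(z)\,dz$. The kernel of $UU^*$ is
\[
\int\zeta(t)\zeta(t')e^{-i\Phi(z)}\,dz,\qquad\Phi=\tau(x)\log t-\tau(x')\log t',
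\]
where $t=z-x$ and $t'=z-x'$. A direct computation gives
\[
\Phi''+\frac{\Phi'}{t'}=\frac{\tau(x)\,(x'-x)}{t^2\,t'}.
\]
So $|\Phi'|+|\Phi''|\gtrsim T|x-x'|$ on the interval where $t,t'\in[1/2,2]$. As $\Phi'$ is a rational function of bounded degree, this interval splits into $O(1)$ subintervals, on each of which $\Phi'$ is monotone and one of $|\Phi'|$, $|\Phi''|$ is $\gtrsim T|x-x'|$. By van der Corput's lemma and the trivial bound, the kernel is $O((T|x-x'|)^{-1/2})$.

The hypothesis on $\nu$ gives $\sup_x\int|x-x'|^{-1/2}d\nu(x')\ls1$. Hence $\|U\|\ls T^{-1/4}$ by Schur's test. As $\tau(x)$ was arbitrary,
\[
\int\sup_{T\leq\tau\leq2T}|\M\nu(x,\tau)|\,d\nu(x)\ls T^{-1/4}\|f\|_2+T^{-1}\ls T^{-5/24}.
\]
Multiplying by \eqref{L2} proves the lemma.
\end{proof}

We can now prove Theorem \ref{T2}. We will choose constants $T$, then $k$, then $\ga$ and $\kappa$, and finally $c$, all depending only on $d$. We require $\ga\leq\min(1/24,1/p)$ and $\kappa\leq1/10$. Suppose that $n\geq2p$ and $\log(1/\de)\leq cn$. We will find a hyperbolic corner in $A$.

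For $0\leq j\leq n-p$ put $j_1=\cdots=j_{d-1}=j$ and $j_d=-(d-1)j$. If $c$ is small enough, Lemma \ref{Lscale} provides a $j$ for which the sets $A^i:=A^i_{j_i+p}$ satisfy
\begin{equation}\label{goodj}
\sum_{i=1}^d\mu(A\setminus A^i)\leq\kappa^2.
\end{equation}
Put $\la_i=2^{j_i}$, so that $\la_1\cdots\la_d=1$.

Let $I$ be an $(i,j_i+p)$-segment which meets $A$ in positive measure. Identify $I$ with $[0,W)$ by translating it and dilating by $\la_i^{-1}$. Let $\nu_I$ be the measure on $[0,W)$ with density $\1_{A^i\cap I}/F^i_{j_i+p}$. A dyadic subinterval either misses $A^i$ or contains a point of $A^i$, and in both cases
\begin{equation}\label{frost}
\nu_I(J)\leq2^{\ga l}|J|\qquad\text{for dyadic } J\subseteq[0,W)\text{ of length }2^{-l}W.
\end{equation}
In particular Lemma \ref{Lmellin} applies to $\nu_I$. The total mass of $\nu_I$ is $W(1-\beta_I)$, where $\beta_I$ is the proportion of $A\cap I$ outside $A^i$. Also $\nu_I/W$ is the restriction to $A^i$ of the conditional measure of $\mu$ on $I$.

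For $x\in A$ let $I_i$ be the $(i,j_i+p)$-segment through $x$, and let $\tilde x_i\in[0,W)$ be the position of $x$ in $I_i$. Write $m_i(\tau)=\M\nu_{I_i}(\tilde x_i,\tau)$, so that $|m_i|\leq W$. We discard $x$ if one of the following holds for some $i$.
\begin{itemize}
\item $x\notin A^i$ or $\beta_{I_i}>\kappa$. By \eqref{goodj} this removes $\mu$-measure at most $\kappa^2+\kappa$.
\item $x\in A^i$ and $\tilde x_i\geq W-2$. By \eqref{frost} this removes at most $4d/W\leq1/8$.
\item $x\in A^i$ and $\int_{|\tau|\geq T}|m_i|^3\,d\tau>T^{-1/16}$. By Lemma \ref{Lmellin} this removes $O(T^{-1/16})$, which is at most $1/4$ for large $T$.
\end{itemize}
Fix a point $x\in A$ which is not discarded.

We compare $m_i$ with $m_0(\tau):=\int K_\tau(t)\,dt$, the Fourier transform of the function $\omega_0(v)=\zeta(e^v)e^v$. As $\omega_0$ is smooth, non-negative and positive at $0$, the number
\[
4b:=\int m_0^d\,d\tau=2\pi\,(\omega_0*\cdots*\omega_0)(0)
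\]
is positive. Since $d\geq3$, H\"older's inequality gives
\[
\int_{|\tau|\geq T}|m_1\cdots m_d|\,d\tau\leq W^{d-3}\,T^{-1/16}.
\]
Fix $T$ so large that this is at most $b$, and that $\int_{|\tau|\geq T}|m_0|^d\,d\tau\leq b$.

For the low frequencies we use that a Frostman bound with constant $1$ and nearly full exponent forces near equidistribution, an observation also used in \cite{KOS}. Summing over the dyadic intervals $J$ of length $2^{-k}W$, we get from \eqref{frost}
\[
\sum_J\big|\nu_{I_i}(J)-|J|\big|=2\sum_J\big(\nu_{I_i}(J)-|J|\big)_++W\beta_{I_i}\leq2W(2^{\ga k}-1)+W\kappa.
\]
For $|\tau|\leq T$ the function $K_\tau(\cdot-\tilde x_i)$ is supported in $[0,W]$, is bounded by $1$, and has Lipschitz constant $O(T)$. Hence
\[
|m_i(\tau)-m_0(\tau)|\ls T2^{-k}+(2^{\ga k}-1)+\kappa.
\]
Choose $k$ large and then $\ga,\kappa$ small, so that $\int_{|\tau|\leq T}|m_1\cdots m_d-m_0^d|\,d\tau\leq b$. Altogether $|\int m_1\cdots m_d\,d\tau-4b|\leq3b$, so this integral is not zero.

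Finally, $m_i$ is the Fourier transform of the bounded, compactly supported function
\[
\omega_i(v)=\zeta(e^v)\,e^v\,\1_{A^i}(x+\la_ie^ve_i)\big/F^i_{j_i+p}(x).
\]
The convolution $\omega_1*\cdots*\omega_d$ is continuous, and by Fourier inversion it does not vanish at $0$. So there are $v_1,\ldots,v_d$ with sum zero and $\omega_i(v_i)>0$. The numbers $t_i=\la_ie^{v_i}$ have product $1$, and $x+t_ie_i\in A$ for all $i$. This contradiction shows that $\de<e^{-cn}$, and proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}.}

We divide the possible leg lengths into $m$ blocks, each of multiplicative width $L^2$. For one block, we give each row a pattern $S_a$ and each column a pattern $T_b$, and keep a point only if the labels $a$ and $b$ match. Matching costs a power of $L$ in density. The main point is that this cost can be paid only once for all the blocks, each of which then costs just a constant factor.

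The following lemma, proved in Section 6, handles one block. For a large integer $L$ put
\[
\eps=L^{-140},\qquad P=L^{600},\qquad\Sigma=\Z/P\Z.
\]
By a \emph{square} we mean one of the half-open squares of side $\eps$ in the grid partition of $[0,4L)^2$.

\begin{lemma}\label{Lblock}
There is an absolute constant $c_1>0$ such that the following holds for all large $L$. There are sets $S_a,T_a\subseteq\R$, $a\in\Sigma$, and for each square $Q$ there are a permutation $\pi_Q$ of $\Sigma$ and a set $\Sigma_Q\subseteq\Sigma$ with $|\Sigma_Q|\geq c_1P$, such that whenever $(x,y)\in Q$, $a\in\Sigma_Q$ and $b=\pi_Q(a)$:
\begin{enumerate}
\item[(i)] $x\in S_a$ and $y\in T_b$;
\item[(ii)] there is no $t$ with $1/L\leq|t|\leq L$, $\ x+t\in S_a$ and $\,y-1/t\in T_b$.
\end{enumerate}
\end{lemma}

We now pass a single label through the permutations of all the blocks. The device is reminiscent of permutation branching programs \cite{Ba}, and the correlation between the two labels resembles the nonlocal boxes of \cite{PR}. Put $B=4L/\eps=4L^{141}$.

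\begin{lemma}\label{Lchain}
Let $m\geq1$, $\la>0$ and $\la_i=\la B^{i-1}$ for $1\leq i\leq m$. There is a Borel coloring of $\R^2$ with at most $\exp(O(m+\log L))$ colors which has no monochromatic triple
\begin{equation}\label{triple}
(x,y),\ (x+t,y),\ (x,y-1/t)\qquad\text{with}\quad|t|\in\bigcup_{i=1}^m[\la_i/L,\la_iL].
\end{equation}
\end{lemma}

\begin{proof}
For $(x,y)\in\R^2$ let $x_i,y_i\in[0,4L)$ be the residues of $x/\la_i$ and $\la_iy$ modulo $4L$. Let $Q_i=Q_i(x,y)$ be the square containing $(x_i,y_i)$. It is determined by
\[
\lfloor x/(\eps\la_i)\rfloor\bmod B\qquad\text{and}\qquad\lfloor\la_iy/\eps\rfloor\bmod B.
\]
As $i$ increases, the first numbers run through consecutive base $B$ digits of $x/(\eps\la_1)$ in \emph{increasing} order of significance. The second run through consecutive digits of $\la_my/\eps$ in \emph{decreasing} order of significance. Consequently,
\begin{equation}\label{digits}
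\begin{aligned}
x_i+t/\la_i\in[0,4L)\ &\Longrightarrow\ Q_l(x+t,y)=Q_l(x,y)\ \text{ for all } l>i,\\
y_i+\la_is\in[0,4L)\ &\Longrightarrow\ Q_l(x,y+s)=Q_l(x,y)\ \text{ for all } l<i.
\end{aligned}
\end{equation}
We use one further, finer digit of each coordinate as a label in $\Sigma$:
\[
u(x)=\lfloor Px/(\eps\la_1)\rfloor\bmod P,\qquad w(y)=\lfloor P\la_my/\eps\rfloor\bmod P.
\]
All these digits are periodic. On a common period they are independent and uniformly distributed.

Fix $\rho_1,\ldots,\rho_m\in\Sigma$. For a point $(x,y)$ set $z_m=w(y)$ and define, for $i=m,m-1,\ldots,1$,
\begin{equation}\label{chain}
a_i=z_i+\rho_i,\qquad z_{i-1}=\pi_{Q_i}(a_i).
\end{equation}
Let $E$ be the set of points such that
\[
z_0=u(x),\qquad\text{and}\qquad(x_i,y_i)\in[L,3L)^2,\quad a_i\in\Sigma_{Q_i}\quad\text{for all } i.
\]
By construction, $a_i$ is determined by $w(y)$ and the squares $Q_l$ with $l>i$. On the set $E$ we can also run \eqref{chain} backwards from $z_0=u(x)$. So there $z_{i-1}$ is determined by $u(x)$ and the squares $Q_l$ with $l<i$.

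Suppose that $E$ contains a triple \eqref{triple}, with $\tau=t/\la_i$ satisfying $1/L\leq|\tau|\leq L$. Let $a$ and $b=\pi_{Q_i}(a)$ be the values of $a_i$ and $z_{i-1}$ at $(x,y)$. Both $x_i+\tau$ and $y_i-1/\tau$ lie in $[0,4L)$, so \eqref{digits} applies.

The point $(x+t,y)$ has the same $w(y)$ and the same $Q_l$, $l>i$, as $(x,y)$. Hence its value of $a_i$ is $a$. As this point is in $E$, property (i) gives $x_i+\tau\in S_a$. The point $(x,y-1/t)$ is in $E$ and has the same $u(x)$ and the same $Q_l$, $l<i$, as $(x,y)$. Hence its value of $z_{i-1}$ is $b$, and (i) gives $y_i-1/\tau\in T_b$. This contradicts (ii) at $(x_i,y_i)$. Thus $E$ contains no triple \eqref{triple}.

To estimate the density of $E$, choose $\rho_1,\ldots,\rho_m$ independently and uniformly. For each fixed point, $(a_1,\ldots,a_m)$ is then uniform in $\Sigma^m$. So $a_i\in\Sigma_{Q_i}$ holds for all $i$ with probability at least $c_1^m$. The conditions $(x_i,y_i)\in[L,3L)^2$ depend only on the squares $Q_i$, and hold on a set of density $4^{-m}$. The digit $u(x)$ is independent of everything else, so the condition $z_0=u(x)$ contributes a factor $1/P$. For some choice of the $\rho_i$, the density of $E$ is therefore at least
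\[
\theta:=(c_1/4)^m/P.
\]

The set $E$ is a periodic union of cells of a rectangular grid, and may be viewed as a subset of the group $\Gamma=(\Z/PB^m\Z)^2$. If $r>\theta^{-1}\log|\Gamma|$, the expected number of elements missed by $r$ random translates of $E$ is at most $|\Gamma|(1-\theta)^r<1$. So the plane is covered by $\exp(O(m+\log L))$ translates of $E$. Color each point by the first translate which contains it.
\end{proof}

To prove Theorem \ref{T3} we may assume that $R$ is large. Take
\[
L=\big\lceil\exp\sqrt{\log R}\,\big\rceil,\qquad m=\big\lceil\sqrt{\log R}\,\big\rceil,
\]
so that $B^m\geq R^2$. Apply Lemma \ref{Lchain} with $\la=L^j/R$ for $j=0,1,\ldots,141$. As $B\leq L^{142}$, the resulting intervals $[\la_i/L,\la_iL]$ cover $[1/R,R]$. Take the common refinement of these $142$ colorings and of their reflections in the horizontal axis. It has $\exp(O(\sqrt{\log R}))$ colors, and no monochromatic triple $(x,y)$, $(x+t,y)$, $(x,y\pm1/t)$ with $1/R\leq|t|\leq R$. This proves Theorem \ref{T3}.

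\section{Patterns from unimodular lattices.}

It remains to prove Lemma \ref{Lblock}. The map $x+t\mapsto y-1/t$ is a M\"obius transformation, and such maps nearly preserve the quality of rational approximations. We let $S_a$ consist of well approximable numbers and $T_b$ of badly approximable ones, relative to lattices which serve as the labels.

Let $X$ be the space of lattices $h\Z^2$, $h\in SL_2(\R)$, with its $SL_2(\R)$-invariant probability measure $\mm$. Put
\[
N=L^{20},\qquad\eta=10^{-5}/\log N,
\]
so that $\eps=N^{-7}$. For $\La\in X$, $z\in\R$ and $1\leq j\leq6$, we say that $\mathcal P_j(\La,z)$ holds if there is $(p,q)\in\La$ with
\begin{equation}\label{level}
NL^{-2j}\leq|q|\leq N^2L^{2j}\qquad\text{and}\qquad|q|\,|qz-p|\leq2^j\eta.
\end{equation}
Such a vector has $L^8\leq|q|\leq L^{52}$ and $|qz-p|\leq1$. For $x,y\in\R$ define $g_{x,y}\in SL_2(\R)$ by
\[
g_{x,y}(p,q)=\big(y(p-xq)-q,\ p-xq\big).
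\]

\begin{lemma}\label{Lstable}
Let $L$ be large and $1\leq j\leq5$.
\begin{enumerate}
\item[(a)] Let $|z|\leq6L$, $|z'-z|\leq L^3\eps$, and let $h\in SL_2(\R)$ satisfy $\|h-I\|\leq\eps$. Then $\mathcal P_j(\La,z)$ implies $\mathcal P_{j+1}(h\La,z')$.
\item[(b)] If $1/(2L)\leq|t|\leq2L$, then $\mathcal P_j(\La,x+t)$ implies $\mathcal P_{j+1}(g_{x,y}\La,y-1/t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A vector $(p,q)$ as in \eqref{level} has length $O(LN^3)$, so $h$ moves it by $O(LN^3\eps)$. Thus $|q|$ changes by a factor between $1/2$ and $2$, and $qz-p$ changes by $O(L^3N^3\eps)$. The product in \eqref{level} changes by $O(L^3N^6\eps)=O(L^{-17})$, which is less than $\eta$.

(b) Let $e=q(x+t)-p$ and $(p',q')=g_{x,y}(p,q)$. Then
\[
q'=qt-e,\qquad q'(y-1/t)-p'=e/t.
\]
As $|e|\leq1\leq|qt|/2$, we have $\frac12|qt|\leq|q'|\leq\frac32|qt|$. Hence $L^{-2}\leq|q'/q|\leq L^2$, and $|q'|\,|e/t|\leq\frac32|q|\,|e|$.
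\end{proof}

Let $X_L$ be the set of lattices $h\Z^2$ with $\|h\|\leq C_1L$, where $C_1$ is a large absolute constant.

\begin{lemma}\label{Lmeasure}
There is an absolute constant $c_2>0$ such that for all large $L$ and all $x,y\in[0,4L]$ there is a set of lattices $\La$, of measure at least $c_2$, for which $\La,\,g_{x,y}\La\in X_L$, $\ \mathcal P_1(\La,x)$ holds, and $\mathcal P_6(g_{x,y}\La,y)$ fails.
\end{lemma}

\begin{proof}
Let $E_l\subseteq\R/\Z$ be the set of $\alpha$ with $|\alpha-k/l|\leq\eta/l^2$ for some $k$ coprime to $l$. Let $\mathcal A$ be the set of $\alpha\in[2,3]$ which belong to some $E_l$ with $N\leq l\leq N^2$. We bound $|\mathcal A|$ from below by the overlap estimate of Duffin and Schaeffer \cite{DS}. With $\varphi$ denoting Euler's function,
\[
\sum_{N\leq l\leq N^2}|E_l|=2\eta\sum_{N\leq l\leq N^2}\frac{\varphi(l)}{l^2}=2\eta\Big(\frac6{\pi^2}\log N+O(1)\Big)\asymp1.
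\]
If $l<l'$, the intervals around reduced fractions $k/l$ and $k'/l'$ can meet only if $0<|kl'-k'l|\leq2\eta l'/l$. The number $kl'-k'l$ is a multiple of $\gcd(l,l')$, and each multiple arises from $\gcd(l,l')$ pairs $(k,k')$ with $0\leq k<l$. So there are at most $4\eta l'/l$ such pairs, and $|E_l\cap E_{l'}|\leq8\eta^2/(ll')$. Summing gives $\sum_{l,l'}|E_l\cap E_{l'}|\ls1$. By Cauchy-Schwarz, $|\mathcal A|\gtrsim1$.

Let $\mathcal B$ be the set of $\beta\in[0,1]$ such that $l\,|k-\beta l|>768\eta$ for all integers $k,l$ with $1\leq l\leq N^3$. Its complement in $[0,1]$ has measure at most $\sum_{l\leq N^3}1536\eta/l\leq1/2$.

For $\alpha>\beta$ and $r>0$ define $h_{\alpha,\beta,r}\in SL_2(\R)$ by
\[
h_{\alpha,\beta,r}(k,l)=(p_0,q_0):=\Big(r(k-\alpha l),\ \frac{k-\beta l}{r(\alpha-\beta)}\Big).
\]
These are smooth coordinates on an open subset of $SL_2(\R)$, so Haar measure has a positive continuous density in them. The projection to $X$ is boundedly many-to-one on compact sets. Hence the lattices $\La_0=h_{\alpha,\beta,r}\Z^2$ with $(\alpha,\beta,r)\in\mathcal A\times\mathcal B\times[1,2]$ form a set of measure $\gtrsim1$. By invariance, so do the lattices
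\[
\La=\{(p_0+xq_0,\,q_0):(p_0,q_0)\in\La_0\}.
\]
For these, $g_{x,y}\La=\{(yp_0-q_0,\,p_0):(p_0,q_0)\in\La_0\}$, and both $\La$ and $g_{x,y}\La$ lie in $X_L$. For $(\La,x)$ the two quantities in \eqref{level} are $|q_0|$ and $|p_0q_0|$. For $(g_{x,y}\La,y)$ they are $|p_0|$ and $|p_0q_0|$. Note that $1\leq\alpha-\beta\leq3$.

As $\alpha\in\mathcal A$, there are $k,l$ with $N\leq l\leq N^2$ and $|k-\alpha l|\leq\eta/l$. For this vector $|rq_0-l|\leq1$. So $l/4\leq|q_0|\leq2l$ and $|p_0q_0|\leq2\eta$, which gives $\mathcal P_1(\La,x)$.

Suppose that $\mathcal P_6(g_{x,y}\La,y)$ holds. Then some $(k,l)$ has $L^8\leq|p_0|\leq L^{52}$ and $|p_0q_0|\leq64\eta$. Thus $|k-\beta l|\leq6|q_0|\leq1$. From $(\alpha-\beta)l=(k-\beta l)-p_0/r$ we get $1\leq|l|\leq2|p_0|\leq N^3$. So $|l|\,|k-\beta l|\leq12|p_0q_0|\leq768\eta$, contrary to $\beta\in\mathcal B$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lblock}]
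We replace the maps $g_{x,y}$ by permutations of cells of equal measure, as in Lax \cite{La}. Call a subset of $X$ \emph{small} if any two of its lattices satisfy $\La'=h\La$ for some $h\in SL_2(\R)$ with $\|h-I\|\leq\eps$.

The matrices in $SL_2(\R)$ of norm at most $C_1L$ can be covered by $O((L^2/\eps)^4)=O(L^{568})$ compact sets of such matrices, each of diameter at most $\eps/(C_1L)$. Since $\|h^{-1}\|=\|h\|$ on $SL_2(\R)$, each of these projects to a small set. So $X_L$ is a disjoint union of $O(L^{568})$ small Borel sets. Cut each of them into cells of measure $1/P$ and a remainder of measure less than $1/P$. Then cut the union of the remainders and $X\setminus X_L$ into cells of measure $1/P$. This gives a partition $X=\bigcup_{a\in\Sigma}X_a$ into cells of equal measure, in which the small cells cover $X_L$ up to measure $O(L^{-32})$. Pick $\La_a\in X_a$ and define
\[
S_a=\{z:\ \mathcal P_2(\La_a,z)\text{ holds}\},\qquad T_a=\{z:\ \mathcal P_5(\La_a,z)\text{ fails}\}.
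\]

Fix a square $Q$ with lower left corner $(x_0,y_0)$, and let $g=g_{x_0,y_0}$. Call a pair $(a,b)$ \emph{admissible} if $X_a$ and $X_b$ are small, and there is $\La\in X_a$ with $g\La\in X_b$ for which $\mathcal P_1(\La,x_0)$ holds and $\mathcal P_6(g\La,y_0)$ fails. The matrix
\[
D_{ab}=P\,\mm(X_a\cap g^{-1}X_b)
\]
is doubly stochastic, because $g$ preserves $\mm$. By Lemma \ref{Lmeasure}, the sum of its entries over the admissible pairs is at least $(c_2-O(L^{-32}))P\geq c_2P/2$. By Birkhoff's theorem, $D$ is a convex combination of permutation matrices. So there is a permutation $\pi_Q$ such that $(a,\pi_Q(a))$ is admissible for at least $c_2P/2$ labels $a$. Let $\Sigma_Q$ be the set of these labels, and let $c_1=c_2/2$.

Let $(x,y)\in Q$, and let $(a,b)$ be admissible, with $\La$ as in the definition. By Lemma \ref{Lstable}(a), $\mathcal P_1(\La,x_0)$ implies $\mathcal P_2(\La_a,x)$, so $x\in S_a$. Likewise $\mathcal P_5(\La_b,y)$ would imply $\mathcal P_6(g\La,y_0)$, so $y\in T_b$. This proves (i).

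For (ii), suppose that $1/L\leq|t|\leq L$ and $x+t\in S_a$. Write $x+t=x_0+t_0$. Then $|t_0-t|\leq\eps$, so $1/(2L)\leq|t_0|\leq2L$ and
\[
|(y_0-1/t_0)-(y-1/t)|\leq\eps+2L^2\eps\leq L^3\eps.
\]
Applying parts (a), (b) and (a) of Lemma \ref{Lstable} in turn, we obtain
\begin{align*}
\mathcal P_2(\La_a,x+t)\ &\Longrightarrow\ \mathcal P_3(\La,x_0+t_0)\\
&\Longrightarrow\ \mathcal P_4(g\La,y_0-1/t_0)\ \Longrightarrow\ \mathcal P_5(\La_b,y-1/t).
\end{align*}
Hence $y-1/t\notin T_b$, as required.
\end{proof}

\end{document}
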